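\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\Kk}{\mathscr{K}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}{\mathrm{av}}

\begin{document}

\title[Free Araki-Woods factors near Lebesgue spectrum]{Rigidity of Free
Araki-Woods Factors near Lebesgue Spectrum.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition on the spectral measure of a mixing orthogonal
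representation under which the free quasi-free state of the associated
free Araki-Woods factor is unique up to unitary conjugacy, among mixing
free quasi-free states. The condition holds for Riesz products and Kakutani
product measures whose coefficients decay as fast as $k^{-1/2}$. These
measures have Hausdorff dimension one, and their convolution squares may be
absolutely continuous. We show that the factor then remembers the singular
part of the representation, multiplicity included. For purely singular
representations we compute the outer automorphism group. In particular, we
completely classify the free Araki-Woods factors of Riesz products with
power-law coefficients.
\end{abstract}

\maketitle

\section{Introduction.}

To an orthogonal representation $U$ of $\R$, Shlyakhtenko
\cite{sh:quasifree} associated a von Neumann algebra $\Gamma(U)$, the free
Araki-Woods factor, and a state $\phi_U$ on it, the free quasi-free state.
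The basic question about these factors is how much of $U$ they remember.
For almost periodic $U$ it was answered in \cite{sh:quasifree} by means of
Connes' Sd invariant \cite{connes:full}. In \cite{sh:full}, Shlyakhtenko
used Connes' $\tau$ invariant to obtain a continuum of examples without
almost periodic weights. He also introduced a spectral invariant
$\mathscr{S}$ and showed, using free entropy, that Lebesgue spectrum can be
told apart from a spectrum all of whose convolution powers are singular.
Hayes \cite{hayes} later extended this use of free entropy to arbitrary
singular measures. Houdayer, Shlyakhtenko and Vaes \cite{hsv} classified a
large family by proving that the free quasi-free state is essentially unique
when the spectral measure has an atom different from $0$; see \cite{isono}
for a $q$-deformed version, and \cite{stv} for the complexity of the
problem. The argument of \cite{hsv} needs a non-amenable centralizer.

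We consider mixing representations. Here the centralizer of $\phi_U$ is
trivial and the $\tau$ invariant is the usual topology, and the results just
quoted do not separate one singular measure from another. Our main
example is the Riesz product
\[
\mu_a=\prod_{k\geq1}(1+a_k\cos n_kx)\,\frac{dx}{2\pi}
\quad\text{on }[-\pi,\pi],\qquad n_{k+1}\geq3n_k,\quad a_k\to0 .
\]
By a theorem of Zygmund, $\mu_a$ is singular if and only if
$\sum a_k^2=\infty$. It is then only barely singular: it has Hausdorff
dimension one, and $\mu_a*\mu_a$ is absolutely continuous if
$\sum a_k^4<\infty$. We show that the factor nevertheless remembers $\mu_a$,
provided that
\begin{equation}\label{eq:loglog}
\limsup_{\epsilon\to0}\ \frac{1}{\log\log(1/\epsilon)}
\sum_{|a_k|\geq\epsilon}a_k^2=\infty .
\end{equation}
More precisely, let $U$ and $V$ be mixing. Suppose that the spectral measure
of $U$ is not singular with respect to such a Riesz product, or more
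generally with respect to a \emph{self-averaging} measure
(Definition \ref{def:sa}). Then every isomorphism
$\Gamma(U)\to\Gamma(V)$ is an inner perturbation of one that preserves the
free quasi-free states (Theorem \ref{thm:unique}), and the singular parts of
$U$ and $V$ are equivalent. If $U$ is purely singular, then $U\cong V$ and
$\Out(\Gamma(U))$ is the group of orthogonal operators commuting with $U$
(Theorem \ref{thm:class}). For $a_k=ck^{-\beta}$ this gives a complete
classification with a sharp transition. All $\beta>1/2$ give the same
factor, while for $\beta\leq1/2$ the factor determines both $c$ and $\beta$
(Corollary \ref{cor:riesz}).

The proof uses Popa's malleable deformation and spectral gap method
\cite{popa:bernoulli,popa:ozawa}, in the form adapted to free Araki-Woods
factors in \cite{hr}. As in \cite{hsv}, the aim is to show that a Connes
cocycle is rigid under the deformation. A spectral gap estimate gives
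no information at a single large time $t$, because $\hat\mu(t)$ is small
there. We therefore sum over many times, with the trigonometric polynomials
that are classically used to prove the singularity of Riesz products
\cite{zygmund,bm,peyriere}. This yields two estimates. The first says that a
certain random variable, which records how far the cocycle has been moved,
is almost constant. The second says that its mean cannot be slightly less
than $1$. Continuity in the deformation parameter then keeps the mean close
to $1$. No free entropy is used.

We do not settle the classification of all free Araki-Woods factors. We
only compare mixing representations with one another, and a doubly
logarithmic gap remains between \eqref{eq:loglog} and Zygmund's condition;
see Remark \ref{rem:open}.

\section{Some examples of singular measures on $\R$.}

This section fixes notation and collects the facts from harmonic analysis
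that we need.

\subsection{Self-averaging measures.}

For a finite measure $\mu$ on $\R$ put $\hat\mu(t)=\int e^{itx}d\mu(x)$.
We call $\mu$ \emph{Rajchman} if $\hat\mu$ vanishes at infinity. This
property passes to measures absolutely continuous with respect to $\mu$, and
to convolutions of $\mu$ with any finite measure. A representation of $\R$
is \emph{mixing} if its spectral measure is Rajchman. All Hilbert spaces are
separable, and inner products are linear in the first variable. For a
trigonometric polynomial $f(x)=\sum_tc(t)e^{itx}$, with finitely many real
frequencies $t$, we write $\|f\|_A=\sum_t|c(t)|$.

\begin{defn}\label{def:sa}
A compactly supported probability measure $\mu$ on $\R$ is
\emph{self-averaging} if there are an integer $q\geq1$ and trigonometric
polynomials $f_n$ such that the functions
$\Phi_n(y)=\int f_n(x+y)\,d\mu(x)$ have the following properties:
\begin{enumerate}
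\item[(a)] $\Phi_n(y)=\sum_tp_n(t)e^{ity}$, with $p_n(t)\geq0$ and
$\sum_tp_n(t)=1$;
\item[(b)] $\delta_n^2:=\sup_y\int|f_n(x+y)-\Phi_n(y)|^2d\mu(x)$ tends to $0$;
\item[(c)] $\|f_n\|_A^8\iint|\Phi_n(x-x')|^{2q}d\mu(x)d\mu(x')$ tends to $0$.
\end{enumerate}
\end{defn}

Condition (b) says that $\Phi_n(y)$ can be read off from $x+y$, for a
$\mu$-typical $x$. Let $s,s'$ be independent random variables with law
$p_n^{*q}$. For any finite measure $\nu$,
\begin{equation}\label{eq:HS}
\E|\hat\nu(s-s')|^2=\iint|\Phi_n(x-x')|^{2q}d\nu(x)d\nu(x').
\end{equation}

\begin{lem}\label{lem:escape}
A self-averaging measure has no atoms, and $p_n([-T,T])\to0$ for every $T$.
\end{lem}

\begin{proof}
By (a), $\|f_n\|_A\geq1$, so the double integral in (c) tends to $0$. Since
$\Phi_n(0)=1$, there are no atoms. Choose $l>0$ with $|\hat\mu|\geq1/2$ on
$[-ql,ql]$. By \eqref{eq:HS}, the double integral is at least
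$p_n(I)^{2q}/4$ for every interval $I$ of length $l$.
\end{proof}

\subsection{Riesz products and Kakutani measures.}

Let $a_k\in(-1,1)$ with $a_k\to0$. For $\epsilon>0$ put
\[
I_\epsilon=\{k:\epsilon^2\leq|a_k|\leq\epsilon\},\qquad
W_\epsilon=\sum_{k\in I_\epsilon}a_k^2 .
\]
If $W_\epsilon$ stays bounded as $\epsilon\to0$, then summing over
$\epsilon=2^{-2^j}$ shows that \eqref{eq:loglog} fails. So under
\eqref{eq:loglog} there is a sequence $\epsilon\to0$ along which
$W_\epsilon\to\infty$.

Fix positive integers $n_k$ with $n_{k+1}\geq3n_k$. The finite sums
$\sum j_kn_k$ with $j_k\in\{0,\pm1\}$ are distinct. The Riesz product
$\mu_a$ is the probability measure on $[-\pi,\pi]$, without atoms, such that
\[
\hat\mu_a\Big(\sum j_kn_k\Big)=\prod_k(a_k/2)^{|j_k|},
\]
and whose Fourier transform vanishes at all other integers
\cite[V.7]{zygmund}. It is symmetric and Rajchman.

\begin{prop}\label{prop:riesz}
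If \eqref{eq:loglog} holds, then $\mu_a$ is self-averaging.
\end{prop}

\begin{proof}
Take $\epsilon<1$ with $W=W_\epsilon\geq1$, and put
\[
f(x)=\frac2W\sum_{k\in I_\epsilon}a_ke^{in_kx}.
\]
Then $\Phi(y)=\sum_{k\in I_\epsilon}p_ke^{in_ky}$ with $p_k=a_k^2/W$, so (a)
holds. Since $\hat\mu_a(n_k-n_l)=a_ka_l/4$ for $k\neq l$, the functions
$e^{in_kx}-a_k/2$ are orthogonal in $L^2(\mu_a)$, of norm at most $1$. Hence
the supremum in (b) is at most $4/W$. Also $\|f\|_A\leq2\epsilon^{-2}$.

Let $\nu$ be the image of $\mu_a\otimes\mu_a$ under $(x,x')\mapsto x-x'$,
and let $\vartheta\in\R$. Use the inequality
$e^{uc}\leq\cosh u+c\sinh u$, valid for $|c|\leq1$, and expand the product.
This gives
\begin{align*}
\int\exp\big(\epsilon^{-1}\operatorname{Re}(e^{i\vartheta}\Phi)\big)\,d\nu
&\leq\prod_{k\in I_\epsilon}\Big(\cosh\frac{p_k}{\epsilon}
+\frac{a_k^2}{4}\cos\vartheta\,\sinh\frac{p_k}{\epsilon}\Big)\\
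&\leq\exp\sum_{k\in I_\epsilon}\Big(\frac{p_k^2}{2\epsilon^2}
+\frac{p_ka_k^2}{4\epsilon}\Big)\leq e,
\end{align*}
because $p_k\leq a_k^2\leq\epsilon^2$ and $\sum p_k=1$. Therefore
$\int|\Phi|^{2q}d\nu\leq C_q\epsilon^{2q}$ for every $q$. Along a sequence
$\epsilon\to0$ with $W_\epsilon\to\infty$, we get (b), and (c) with $q=9$.
\end{proof}

The second family consists of the product measures of Kakutani
\cite{kakutani}. Let $d_k\in\{0,1\}$ be independent, with
$\E(-1)^{d_k}=a_k$, and let $\kappa_a$ be the law of
$X=2\pi\sum_{k\geq1}d_k2^{-k}$. It is singular if and only if
$\sum a_k^2=\infty$.

\begin{prop}\label{prop:kakutani}
The measure $\kappa_a$ is Rajchman. If \eqref{eq:loglog} holds, then it is
self-averaging.
\end{prop}

\begin{proof}
Let $\kappa^{(K)}$ be the measure built from $(a_{K+k})_k$. It tends weakly
to the uniform measure on $[0,2\pi]$ as $K\to\infty$, and
$|\hat\kappa_a(t)|\leq|\hat\kappa^{(K)}(2^{-K}t)|$. Choosing $K$ with
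$2^{-K}|t|\in[T,2T]$, we get $\limsup_{|t|\to\infty}|\hat\kappa_a(t)|\leq1/T$
for every $T>0$.

Put $e_k(x)=\exp(i2^{k-1}x)$, so that
$e_k(X)=\prod_{j\geq0}\exp(i\pi d_{k+j}2^{-j})$. Since
$\prod_{j\geq1}\cos(\pi2^{-j-1})=2/\pi$, the mean $m_k=\E e_k(X)$ satisfies
$\frac2\pi|a_k|\leq|m_k|\leq|a_k|$. With $p_k=a_k^2/W_\epsilon$ as before,
put $f=\sum_{k\in I_\epsilon}p_ke_k/m_k$. Then (a) holds and
$\|f\|_A\leq2\epsilon^{-2}$.

Changing the digit $d_l$ changes a sum $\sum c_ke_k(X)$ by at most
$\pi\sum_{k\leq l}|c_k|2^{k-l}$. As a sequence in $l$, this bound has
$\ell^2$ norm at most $2\pi\|c\|_2$. By the Efron--Stein inequality, the
supremum in (b) is $O(1/W_\epsilon)$. If $X'$ is an independent copy of $X$,
then $\Phi(X-X')=\sum p_ke_k(X)\overline{e_k(X')}$ has mean at most
$\epsilon^2$, and its bounded differences have $\ell^2$ norm $O(\epsilon)$.
By the Azuma--Hoeffding inequality,
$\E|\Phi(X-X')|^{2q}\leq C_q\epsilon^{2q}$. We conclude as in
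Proposition \ref{prop:riesz}.
\end{proof}

\subsection{Translates of a singular measure.}

The next lemma is used only in \S\ref{sec:appl}.

\begin{lem}\label{lem:translates}
Let $\mu,\nu_1,\nu_2$ be finite measures on $\R$, with $\mu$ singular with
respect to Lebesgue measure and $\nu_1$ Rajchman. Then $\nu_1\otimes\nu_2$
is singular with respect to the image of $\nu_1\otimes\mu$ under
$(y,x)\mapsto(y,x-y)$.
\end{lem}

\begin{proof}
We show that the Hellinger affinity of these two measures is zero. It equals
$\int A(y)\,d\nu_1(y)$, where $A(y)$ is the affinity of $\mu$ and the
translate of $\nu_2$ by $y$. Let $k_\epsilon$ be the Gaussian density of
variance $\epsilon$, and put $g=(\mu*k_\epsilon)^{1/2}$ and
$g_2=(\nu_2*k_\epsilon)^{1/2}$. Affinity does not decrease under
convolution, so
\[
\int A\,d\nu_1\leq\iint g_2(x-y)g(x)\,dx\,d\nu_1(y)
=\frac1{2\pi}\int\hat\nu_1\,\hat g_2\,\overline{\hat g}\;dt .
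\]
As $\epsilon\to0$, the functions $g$ and $g_2$ stay bounded in $L^2$, the
measures $g^2dx$ are tight, and $g\to0$ almost everywhere because $\mu$ is
singular. Thus $g\to0$ in $L^1$ of each bounded interval, and by tightness
$\hat g\to0$ in $L^2$ of each bounded interval. Since $\hat\nu_1$ vanishes at
infinity, the right side tends to $0$.
\end{proof}

\section{Free Araki-Woods factors and their deformations.}

\subsection{Notation.}

We recall the construction of \cite{sh:quasifree}; for modular theory see
\cite{takesaki}. Let $U$ be a mixing orthogonal representation on a nonzero
real Hilbert space $H_\R$, with complexification $H$. The factor
$M=\Gamma(U)$ acts in standard form on the full Fock space $\F=\F(H)$, and
the vacuum vector $\Omega$ implements $\phi_U$. Let $\Delta$, $J$ and
$S=J\Delta^{1/2}$ be the modular objects. The restriction of $J$ to $H$ is
complex conjugation. After replacing $U_t$ by the equivalent representation
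$U_{-t}$ if necessary, $\Delta^{it}$ is the second quantization of $U_t$. In
particular $\Delta^{it}$ is mixing on $\Omega^\perp$, and the centralizer of
$\phi_U$ is trivial.

The spectral measure $\mu_h$ of a vector $h$ is defined by
$\hat\mu_h(t)=\langle\Delta^{it}h,h\rangle$. Suppose that $h\in H$ and that
$\mu_h$ is supported in $[-R,R]$. Then $\|Sh\|$ and $\|S^*h\|$ are at most
$e^{R/2}\|h\|$. With $\ell$ and $r$ the left and right creation operators,
we have
\[
s(h)=\ell(h)+\ell(Sh)^*\in M,\qquad s'(h)=r(h)+r(S^*h)^*\in M',
\]
and $s(h)\Omega=s'(h)\Omega=h$. The elements $s(h)$ generate $M$.
Conjugation by $\Delta^{it}$ sends $s(h)$ to $s(U_th)$ and $s'(h)$ to
$s'(U_th)$. For vectors $\eta_1,\dots,\eta_N$ we write
\[
\|\eta_i\|_\av=\Big(\frac1N\sum_i\|\eta_i\|^2\Big)^{1/2}.
\]
If $h_1,\dots,h_N\in H$ are orthonormal, with spectral measures supported in
$[-R,R]$, then $\sum_i\ell(Sh_i)\ell(Sh_i)^*\leq e^R$. Hence
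\begin{equation}\label{eq:annih}
\|\ell(Sh_i)^*\eta\|_\av\leq e^{R/2}N^{-1/2}\|\eta\|,
\end{equation}
and the same holds for $r(S^*h_i)^*$.

\subsection{Covariant representations.}

\begin{lem}\label{lem:onesided}
Let $h_1,\dots,h_N$ be as in \eqref{eq:annih}. Let $\pi$ be a normal unital
representation of $M$, and let $X_t=e^{itD}$ be a unitary group with
$X_t\pi(x)X_t^*=\pi(\Delta^{it}x\Delta^{-it})$ for $x\in M$. Let $G$ and
$G_0$ be uniformly continuous functions on $\R$, bounded by $1$, such that
\[
\int|G(x+y)-G_0(y)|^2d\mu_{h_i}(x)\leq\delta^2\qquad\text{for all }y
\text{ and }i.
\]
Then for every unit vector $\eta$,
\[
\big\|G(D)\pi(s(h_i))\eta-\pi(s(h_i))G_0(D)\eta\big\|_\av
\leq\delta+2e^{R/2}N^{-1/2}.
\]
The same statement holds with $M'$ and $s'$ in place of $M$ and $s$.
\end{lem}

\begin{proof}
Let $T(\pi,D)$ be the column with entries
\[
N^{-1/2}\big(G(D)\pi(s(h_i))-\pi(s(h_i))G_0(D)\big).
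\]
The map $y\mapsto T(\pi,D+y)$ is norm continuous. So $\|T(\pi,D)\|$ is at
most the norm of $T(\pi\otimes1,D\otimes1+1\otimes Y)$, where $Y$ is
multiplication by the variable on $L^2(\R)$. The covariant pair
$(\pi\otimes1,X_t\otimes e^{itY})$ is unitarily equivalent to the regular
covariant representation induced from $\pi$. All normal unital
representations of the factor $M$ are quasi-equivalent, so the last norm does
not depend on $(\pi,X)$.

We may therefore work on $\F\otimes L^2(\R)$, with $\pi(x)=x\otimes1$ and
$D=\log\Delta\otimes1+1\otimes Y$. There
$\ell(h)^*e^{itD}\ell(h)=\hat\mu_h(t)e^{itD}$. Consequently the operator
$C_i=G(D)\ell(h_i)-\ell(h_i)G_0(D)$ satisfies
\[
C_i^*C_i=\int|G(x+D)-G_0(D)|^2d\mu_{h_i}(x)\leq\delta^2 .
\]
The two remaining terms contain $\ell(Sh_i)^*$, and each is bounded by
\eqref{eq:annih}. The proof for $M'$ is the same.
\end{proof}

We also need the following standard fact; compare
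\cite[Corollary 3.2]{hsv}.

\begin{lem}\label{lem:eigen}
Let $\omega_1,\omega_2$ be faithful normal states, with trivial
centralizers, on a von Neumann algebra $P$. The unitary group
$[D\omega_1:D\omega_2]_t\Delta_{\omega_2}^{it}$ has an eigenvector if and
only if $\omega_1=v\omega_2v^*$ for a unitary $v\in P$.
\end{lem}

\begin{proof}
The group implements $\sigma^{\omega_1}$ on left multiplications and
$\sigma^{\omega_2}$ on right multiplications. Let $\eta$ be a unit
eigenvector. The state $\langle\,\cdot\,\eta,\eta\rangle$ is invariant under
$\sigma^{\omega_1}$. It therefore has a density affiliated with the
centralizer of $\omega_1$, and so equals $\omega_1$. In the same way,
$\langle\eta\,\cdot\,,\eta\rangle=\omega_2$. The polar decomposition of
$\eta$ is thus $\eta=v\omega_2^{1/2}$, where $v$ is unitary and
$\omega_1=v\omega_2v^*$. Conversely, if $\omega_1=v\omega_2v^*$, then
$v\omega_2^{1/2}$ is an invariant vector.
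\end{proof}

\subsection{Two free quasi-free states on one factor.}\label{sec:setup}

Suppose now that $M=\Gamma(U)=\Gamma(V)$, where $U$ and $V$ are both mixing.
Put $\psi=\phi_U$, $\phi=\phi_V$ and $u_t=[D\psi:D\phi]_t$. The symbols $H$,
$s$, $s'$ always refer to $U$, and we identify $L^2(M)$ with $\F(H)$.

The deformation is built from $V$, as in \cite{hr}. Let
\[
(\tilde M,\tilde\phi)=(\Gamma(V\oplus V),\phi_{V\oplus V})=(M,\phi)*(M,\phi).
\]
We regard $M$ as the first free factor, with conditional expectation $E$.
Rotation by the angle $\theta$ in $V\oplus V$ gives a continuous group of
$\tilde\phi$-preserving automorphisms $\alpha_\theta$ of $\tilde M$, and
$\alpha_{\pi/2}(M)$ is the second free factor. Let $\Hh=L^2(\tilde M)$, and
let $A_\theta$ be the canonical unitary implementation of $\alpha_\theta$ on
$\Hh$. As an $M,M$-bimodule,
\begin{equation}\label{eq:decomp}
\Hh=L^2(M)\oplus\big(L^2(M)\otimes\Kk\otimes L^2(M)\big),
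\end{equation}
where $\Kk$ is spanned by the reduced words that begin and end in the second
free factor. On the second summand, the left action is on the first leg and
the right action is on the last leg. We regard $s'(h)$ as a right
multiplication on $\Hh$. We let $\ell(h)$ act on the first leg and $r(h)$ on
the last, so that the formulas for $s(h)$ and $s'(h)$, and
\eqref{eq:annih}, hold on $\Hh$.

Put $\tilde\psi=\psi\circ E$ and $\xi=\tilde\psi^{1/2}$. Thus $\xi$ is the
vacuum vector of $\F(H)=L^2(M)\subset\Hh$. From now on $\Delta$ denotes the
modular operator of $\tilde\psi$, so that
$\Delta^{it}=u_tJu_tJ\Delta_{\tilde\phi}^{it}$. On the second summand of
\eqref{eq:decomp} this is a tensor product of three unitary groups. The
middle one is mixing, because $V$ is. On the first summand it is
$\Delta_\psi^{it}$. Hence
\begin{equation}\label{eq:mixing}
\Delta^{it}\text{ is mixing on }\xi^\perp ,
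\end{equation}
and $\tilde\psi$ has trivial centralizer.

The following spectral gap estimate is a variant of the free Khintchine
inequality of Haagerup and Pisier \cite{hp}.

\begin{lem}\label{lem:gap}
Let $g,h$ be random unit vectors in $H$, taking finitely many values, with
spectral measures supported in $[-R,R]$. Suppose that the operators
$\E\langle\,\cdot\,,g\rangle g$ and $\E\langle\,\cdot\,,h\rangle h$ have norm
at most $\gamma^2$. Then for all $\eta,\eta'\in\Hh$,
\[
\big|\E\langle s(g)\eta,s'(h)\eta'\rangle
-\langle\eta,\xi\rangle\langle\xi,\eta'\rangle\,\E\langle g,h\rangle\big|
\leq4e^R\gamma\|\eta\|\|\eta'\|.
\]
\end{lem}

\begin{proof}
Let $P_\xi$ be the projection onto $\C\xi$. On $\Hh$ we have
$r(h)^*\ell(g)=\ell(g)r(h)^*+\langle g,h\rangle P_\xi$, and creation
operators on opposite sides commute. Hence
$s'(h)^*s(g)-\langle g,h\rangle P_\xi$ equals
\[
\ell(g)r(h)^*+\ell(g)r(S^*h)+\big(\ell(Sg)r(h)\big)^*+r(S^*h)\ell(Sg)^* .
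\]
For random operators $B,Z$ we have
$\|\E BZ\|\leq\|\E BB^*\|^{1/2}\max\|Z\|$. If $B$ is the left or right
creation operator of a random vector $k$, then
$\|\E BB^*\|=\|\E\langle\,\cdot\,,k\rangle k\|$. So the expectation of each of
the four terms has norm at most $e^R\gamma$.
\end{proof}

\section{Connes cocycles, spectral gap and uniqueness of the state.}

We keep the notation of \S\ref{sec:setup}.

\subsection{The deformed state.}

Put $\psi_\theta=\tilde\psi\circ\alpha_\theta^{-1}$ and
$\xi_\theta=\psi_\theta^{1/2}=A_\theta\xi$. The modular operator of
$\psi_\theta$ is $\Delta_\theta=A_\theta\Delta A_\theta^*$. Let
\[
w_t=[D\psi_\theta:D\tilde\psi]_t=\alpha_\theta(u_t)u_t^*,\qquad
X_t=w_t\Delta^{it}=e^{itD}.
\]
We suppress the dependence of $w_t$, $X_t$ and $D$ on $\theta$. Then
$\Delta_\theta^{it}\eta=w_t(\Delta^{it}\eta)w_t^*$. Since
$\Delta^{it}\xi=\xi$ and $\Delta_\theta^{it}\xi_\theta=\xi_\theta$, we have
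\begin{equation}\label{eq:X}
X_t\xi=w_t\xi,\qquad X_t\xi_\theta=\xi_\theta w_t .
\end{equation}
Moreover,
\begin{equation}\label{eq:cov}
X_t\,\alpha_\theta(s(h))X_t^*=\alpha_\theta(s(U_th)),\qquad
X_t\,s'(h)X_t^*=s'(U_th).
\end{equation}
Let $\rho=\rho_\theta$ be the spectral measure of $D$ at $\xi$, so that
$\hat\rho(t)=\tilde\psi(w_t)$. For fixed $t$ this number is continuous in
$\theta$, and it equals $1$ at $\theta=0$. Let $\nu=\nu_\theta$ be the image
of $\rho\otimes\rho$ under $(y,y')\mapsto y-y'$, so that
$\hat\nu=|\hat\rho|^2$.

\begin{lem}\label{lem:twosided}
For $g,h,\gamma$ as in Lemma \ref{lem:gap}, and for all $t$ and $\theta$,
\[
\big|\E\langle\Delta_\theta^{it}g,h\rangle
-\hat\nu(t)\,\E\langle U_tg,h\rangle\big|\leq4e^R\gamma .
\]
\end{lem}

\begin{proof}
We have
\[
\langle\Delta_\theta^{it}g,h\rangle=\langle(U_tg)w_t^*,w_t^*h\rangle
=\langle s(U_tg)(\xi w_t^*),s'(h)(w_t^*\xi)\rangle .
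\]
Also $\langle\xi w_t^*,\xi\rangle=\overline{\hat\rho(t)}$ and
$\langle\xi,w_t^*\xi\rangle=\hat\rho(t)$. Apply Lemma \ref{lem:gap} to
$U_tg$ and $h$.
\end{proof}

\subsection{Choice of constants.}\label{sec:const}

Assume that the spectral measure of $U$ is not singular with respect to a
self-averaging measure $\mu$, supported in $[-R,R]$. Let $q$, $f_n$,
$\Phi_n$, $p_n$ and $\delta_n$ be as in Definition \ref{def:sa}. We make the
following choices, in this order.

First, put $P_0=99/100$, and fix $0<\lambda\leq1/20$ so small that
\begin{equation}\label{eq:lambda}
(1-P_0)\big(P_0^q-(5+15q)\lambda\big)>18\lambda .
\end{equation}

Second, fix $N$ with $e^RN^{-1/2}\leq\lambda$. There is a set of positive
$\mu$-measure on which $\mu$ is absolutely continuous with respect to the
spectral measure of $U$. Since $\mu$ has no atoms, we can split this set
into $N$ parts of positive $\mu$-measure. We obtain orthonormal vectors
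$h_1,\dots,h_N\in H$ and a constant $C$ such that the spectral measures
$\mu_i=\mu_{h_i}$ satisfy $\mu_i\leq C\mu$. Write $x_i=s(h_i)$ and
$x_i'=s'(h_i)$. These operators have norm at most $b=1+e^{R/2}$.

Third, fix $\theta_0>0$ such that for $0\leq\theta\leq\theta_0$,
\begin{equation}\label{eq:theta}
\max_i\|A_\theta h_i-h_i\|+b\|\xi_\theta-\xi\|\leq\lambda .
\end{equation}

Finally, by (b) and (c) there is $n_0$ such that for $n\geq n_0$ we have
$C\delta_n^2\leq\lambda^2$ and
\begin{equation}\label{eq:n0}
16e^RC^{1/2}\|f_n\|_A^2
\Big(\iint|\Phi_n(x-x')|^{2q}d\mu(x)d\mu(x')\Big)^{1/4}\leq\lambda^2 .
\end{equation}
In the next two subsections we take $n\geq n_0$ and
$0\leq\theta\leq\theta_0$, and we drop the index $n$ from $f$, $\Phi$ and
$p$. Thus $|\Phi|\leq1$, and
\begin{equation}\label{eq:detect}
\int|f(x+y)-\Phi(y)|^2d\mu_i(x)\leq\lambda^2\qquad\text{for all }y
\text{ and }i.
\end{equation}

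\subsection{The variance of $\Phi$ is small.}

\begin{prop}\label{prop:variance}
We have $\Var_\nu(\Phi)\leq(15\lambda)^2$.
\end{prop}

\begin{proof}
Fix $y'\in\R$ and put
\[
G_0(y)=\Phi(y-y'),\qquad G(y)=\frac{f(y-y')}{\max(1,|f(y-y')|)} .
\]
We first show that $\Var_\rho(G_0)\leq(10\lambda)^2$. Let $v=G_0(D)\xi$ and
$v^\circ=v-\langle v,\xi\rangle\xi$. Then
$\Var_\rho(G_0)=\|v^\circ\|^2$.

Radial projection onto the unit disc is $1$-Lipschitz. So by
\eqref{eq:detect}, the functions $G$ and $G_0$ satisfy the hypothesis of
Lemma \ref{lem:onesided} with $\delta=\lambda$. By \eqref{eq:cov}, the lemma
applies both to the representation $\alpha_\theta$ of $M$ and to the right
action on $\Hh$. It gives
\[
\|G(D)\alpha_\theta(x_i)\xi-\alpha_\theta(x_i)v\|_\av\leq3\lambda,\qquad
\|G(D)x_i'\xi-x_i'v\|_\av\leq3\lambda .
\]
Now $\alpha_\theta(x_i)\xi_\theta=A_\theta h_i$ and $x_i'\xi=h_i$. So
$\|\alpha_\theta(x_i)\xi-x_i'\xi\|\leq\lambda$ by \eqref{eq:theta}.
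Therefore
\[
\|\alpha_\theta(x_i)v-x_i'v\|_\av\leq7\lambda .
\]

Next we remove $\alpha_\theta$. By \eqref{eq:X},
$G_0(D)\xi_\theta=\xi_\theta z$, where
$z=\sum_tp(t)e^{-ity'}w_t$ is a contraction in $\tilde M$. Thus
$\|v-\xi_\theta z\|\leq\|\xi-\xi_\theta\|$, and
\begin{align*}
\|(\alpha_\theta(x_i)-x_i)v\|
&\leq2b\|\xi-\xi_\theta\|+\|(\alpha_\theta(x_i)-x_i)\xi_\theta\|\\
&\leq3b\|\xi-\xi_\theta\|+\|A_\theta h_i-h_i\|\leq3\lambda .
\end{align*}
Since $x_i\xi=x_i'\xi$, we conclude that
$\|x_iv^\circ-x_i'v^\circ\|_\av\leq10\lambda$.

On the other hand, $\ell(h_i)$ and $r(h_i)$ are isometries. By
\eqref{eq:annih}, both $\|x_iv^\circ\|_\av$ and $\|x_i'v^\circ\|_\av$ are at
least $(1-\lambda)\|v^\circ\|$. Apply Lemma \ref{lem:gap} with $g=h=h_i$,
where $i$ is uniformly distributed, so that $\gamma=N^{-1/2}$. It gives
$|\frac1N\sum_i\langle x_iv^\circ,x_i'v^\circ\rangle|
\leq4\lambda\|v^\circ\|^2$. Hence
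\[
\|x_iv^\circ-x_i'v^\circ\|_\av^2
\geq\big(2(1-\lambda)^2-8\lambda\big)\|v^\circ\|^2\geq\|v^\circ\|^2 ,
\]
and so $\|v^\circ\|\leq10\lambda$.

We have shown that, for each fixed $y'$, the variance of $\Phi(y-y')$ in $y$
with respect to $\rho$ is at most $100\lambda^2$. Because
$\Phi(-y)=\overline{\Phi(y)}$, the same holds with $y$ and $y'$ exchanged.
By the Efron--Stein inequality,
$\Var_\nu(\Phi)\leq200\lambda^2\leq(15\lambda)^2$.
\end{proof}

\subsection{The mean of $\Phi$ is close to one.}

Put
\[
P_n(\theta)=\int\Phi_n\,d\nu_\theta=\sum_tp_n(t)|\hat\rho_\theta(t)|^2 .
\]

\begin{prop}\label{prop:mean}
For $n\geq n_0$ and $0\leq\theta\leq\theta_0$ we have $P_n(\theta)>P_0$.
\end{prop}

\begin{proof}
The function $P_n$ is continuous and $P_n(0)=1$. It is therefore enough to
obtain a contradiction from $P_n(\theta)=P_0$. Let $i$ be uniformly
distributed on $\{1,\dots,N\}$, and let $s$ be independent of $i$, with law
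$p^{*q}$. Consider the random unit vectors
\[
g=U_sh_i,\qquad g'=A_\theta g=\Delta_\theta^{is}A_\theta h_i ,
\]
and the operator $Z=f(\log\Delta_\theta)$. We show that $Z$ acts almost as
$1$ on $g'$ and almost as $P_0$ on $g$, although $g$ and $g'$ are correlated.

The spectral measure of $\log\Delta_\theta$ at $g'$ is $\mu_i$. So
\eqref{eq:detect} with $y=0$ gives
\begin{equation}\label{eq:gprime}
\|(Z^*-1)g'\|\leq\lambda .
\end{equation}

To treat $g$, fix $i$ and average over $s$ only. By \eqref{eq:HS}, the
square of the Hilbert--Schmidt norm of $\E_s\langle\,\cdot\,,g\rangle g$ is
$\iint|\Phi(x-x')|^{2q}d\mu_i(x)d\mu_i(x')$. So Lemma \ref{lem:twosided}
applies with $h=g$ and
\[
\gamma=C^{1/2}\Big(\iint|\Phi(x-x')|^{2q}d\mu(x)d\mu(x')\Big)^{1/4}.
\]
It says that for every $t$, the number
$\E_s\langle\Delta_\theta^{it}g,g\rangle$ is within $4e^R\gamma$ of
$\hat\nu(t)\hat\mu_i(t)$. The trigonometric polynomial $|f-P_0|^2$ has
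$A$-norm at most $4\|f\|_A^2$. Summing over its frequencies and using
\eqref{eq:n0}, we get
\[
\E_s\|(Z-P_0)g\|^2\leq\iint|f(x+y)-P_0|^2d\mu_i(x)d\nu(y)+\lambda^2 .
\]
Since $P_0$ is the mean of $\Phi$ with respect to $\nu$,
Proposition \ref{prop:variance} and \eqref{eq:detect} bound the double
integral by $(16\lambda)^2$. Hence $\E\|(Z-P_0)g\|^2\leq(17\lambda)^2$. Now
\[
(1-P_0)\langle g,g'\rangle
=\langle(Z-P_0)g,g'\rangle-\langle g,(Z^*-1)g'\rangle .
\]
Together with \eqref{eq:gprime}, this gives
\begin{equation}\label{eq:upper}
(1-P_0)\,|\E\langle g',g\rangle|\leq18\lambda .
\end{equation}

For a lower bound, fix $s$ and average over $i$ only. By \eqref{eq:theta},
$\langle g',g\rangle$ is within $\lambda$ of
$\langle\Delta_\theta^{is}h_i,U_sh_i\rangle$. By Lemma \ref{lem:twosided}
with $\gamma=N^{-1/2}$, the average of the latter over $i$ is within
$4\lambda$ of $\hat\nu(s)$. Finally $\E\hat\nu(s)=\int\Phi^qd\nu$, which is
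within $15q\lambda$ of $P_0^q$ by Proposition \ref{prop:variance}. Thus
\[
|\E\langle g',g\rangle|\geq P_0^q-(5+15q)\lambda .
\]
This contradicts \eqref{eq:upper} and \eqref{eq:lambda}.
\end{proof}

\subsection{Uniqueness of the free quasi-free state.}

\begin{thm}\label{thm:unique}
Let $U$ and $V$ be mixing orthogonal representations of $\R$. Assume that the
spectral measure of $U$ is not singular with respect to some self-averaging
measure. Then for every isomorphism $\Theta:\Gamma(U)\to\Gamma(V)$ there is a
unitary $v\in\Gamma(V)$ such that $\phi_V\circ\Ad v\circ\Theta=\phi_U$.
\end{thm}

\begin{proof}
Identify the two factors by $\Theta$, and use the notation of
\S\ref{sec:setup} and \S\ref{sec:const}. Fix an integer $j$ with
$\theta=\pi/(2j)\leq\theta_0$. By Proposition \ref{prop:mean} and
Lemma \ref{lem:escape}, there are times $t_n$ with $|t_n|\to\infty$ and
$|\hat\rho(t_n)|\geq0.98$.

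We claim that $|\hat\rho(s)|^2\geq1/2$ for every $s\in\R$. Let $t=t_n$, and
let $c=\hat\rho(t)/|\hat\rho(t)|$. Then
$\|(w_t^*-\bar c)\xi\|=(2-2|\hat\rho(t)|)^{1/2}\leq0.2$. By \eqref{eq:X} and
\eqref{eq:theta}, $\|w_s\xi-\xi w_s\|\leq2\|\xi-\xi_\theta\|\leq0.1$. Hence
$\|(w_t^*-\bar c)w_s\xi\|\leq0.4$. Since $X_t$ commutes with $X_s$,
\[
\hat\rho(t)=\langle X_tX_s\xi,X_s\xi\rangle
=\langle\Delta^{it}w_s\xi,w_t^*w_s\xi\rangle .
\]
It follows that $|\langle\Delta^{it_n}w_s\xi,w_s\xi\rangle|\geq0.58$. By
\eqref{eq:mixing}, the left side tends to $|\hat\rho(s)|^2$. This proves the
claim.

By Wiener's theorem $\rho$ has an atom, so the group $X$ has an eigenvector.
The states $\psi_\theta$ and $\tilde\psi$ have trivial centralizers, so by
Lemma \ref{lem:eigen} they are unitarily conjugate. Applying $\alpha_\theta$
repeatedly, we find that $\psi_{\pi/2}$ is unitarily conjugate to
$\tilde\psi$. By the same lemma, the group
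\[
[D\psi_{\pi/2}:D\tilde\psi]_t\,\Delta^{it}
=\alpha_{\pi/2}(u_t)\,Ju_tJ\,\Delta_{\tilde\phi}^{it}
\]
has an eigenvector.

As a left $\alpha_{\pi/2}(M)$-module and right $M$-module,
$\Hh=L^2(M)\otimes\Kk'\otimes L^2(M)$. Here $\Kk'$ is spanned by the empty
word and the reduced words that begin in the first free factor and end in the
second. In this decomposition the group above is
\[
(u_t\Delta_\phi^{it})\otimes\Delta_{\tilde\phi}^{it}|_{\Kk'}\otimes
(Ju_tJ\Delta_\phi^{it}).
\]
A tensor product of unitary groups has an eigenvector only if each factor
has one. So $u_t\Delta_\phi^{it}$ has an eigenvector. A last application of
Lemma \ref{lem:eigen} shows that $\psi$ and $\phi$ are unitarily conjugate.
\end{proof}

\section{Applications to the classification problem.}\label{sec:appl}

\subsection{The singular part of the representation.}

Write $U_{\mathrm{sing}}$ for the singular part of $U$, and
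$H_{\mathrm{sing}}\subset H$ for the subspace on which it acts.

\begin{prop}\label{prop:chaos}
Let $U$ and $V$ be mixing, with complexifications acting on $H$ and $K$.
Suppose that $(\Gamma(U),\phi_U)=(\Gamma(V),\phi_V)$, and identify $\F(H)$
and $\F(K)$ with the GNS space of this state. Then
$H_{\mathrm{sing}}=K_{\mathrm{sing}}$.
\end{prop}

\begin{proof}
In this proof $\Delta$ and $S$ are the modular objects of the common state.
Let $h\in H_{\mathrm{sing}}$ and $k\in K$ have compactly supported spectral
measures, and let $\eta\in K^{\otimes m}$ with $m\geq1$. Write $\otimes_H$
and $\otimes_K$ for concatenation in the two Fock spaces. We compute
$\langle s_K(\Delta^{is}k)\Delta^{it}\eta,h\rangle$ in two ways. First expand
$s_K$ in creation and annihilation operators. Second, write
$h=s_H'(h)\Omega$, commute $s_H'(h)$ with $s_K(\Delta^{is}k)^*$, and expand
$s_H'$. The result is
\begin{multline*}
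\langle\Delta^{is}k\otimes_K\Delta^{it}\eta,h\rangle
+\langle\Delta^{it}\eta,\Delta^{is}Sk\otimes_Kh\rangle\\
=\langle\Delta^{it}\eta,\Delta^{is}Sk\otimes_Hh\rangle
+\langle\Delta^{it}\eta\otimes_HS^*h,\Delta^{is}Sk\rangle .
\end{multline*}
Each of the four terms has the form $\int e^{i(sy_1+ty_2)}dm(y_1,y_2)$ for a
finite complex measure $m$. The spectral measures of $Sk$ and $S^*h$ are
equivalent to the reflections of $\mu_k$ and $\mu_h$. So by the spectral
theorem, $m$ is absolutely continuous with respect to:
\begin{itemize}
\item $\mu_k\otimes\mu_\eta$, for the first term;
\item the image of $\mu_k\otimes\mu_h$ under $(y,x)\mapsto(y,x-y)$, for the
second and third terms;
\item the image of $\mu_\eta\otimes\mu_h$ under $(y,x)\mapsto(x-y,y)$, for
the fourth term.
\end{itemize}
The measure $\mu_h$ is singular, while $\mu_k$ and $\mu_\eta$ are Rajchman.
By Lemma \ref{lem:translates}, the first measure in this list is singular
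with respect to the other two. So the first term vanishes identically. At
$s=t=0$ we get $h\perp k\otimes_K\eta$. Since also $h\perp\Omega$, it follows
that $h\in K$, and hence $h\in K_{\mathrm{sing}}$. By density,
$H_{\mathrm{sing}}\subset K_{\mathrm{sing}}$. The reverse inclusion follows
by symmetry.
\end{proof}

An orthogonal operator $O$ that intertwines $U$ with $V$ induces a
state-preserving isomorphism $\Gamma(O)$, given by $s(h)\mapsto s(Oh)$.

\begin{thm}\label{thm:class}
Let $U$ and $V$ be mixing orthogonal representations of $\R$. Assume that the
spectral measure of $U$ is not singular with respect to some self-averaging
measure, for instance $\mu_a$ or $\kappa_a$ with $a$ satisfying
\eqref{eq:loglog}.
\begin{enumerate}
\item If $\Gamma(U)\cong\Gamma(V)$, then
$U_{\mathrm{sing}}\cong V_{\mathrm{sing}}$.
\item Suppose that $U$ is purely singular. Then $\Gamma(U)\cong\Gamma(V)$ if
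and only if $U\cong V$. Every isomorphism has the form
$\Ad v\circ\Gamma(O)$, and $O\mapsto\Gamma(O)$ identifies the group of
orthogonal operators commuting with $U$ with $\Out(\Gamma(U))$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:unique}, after an inner perturbation we may assume that
the isomorphism preserves the states. Proposition \ref{prop:chaos} then gives
$H_{\mathrm{sing}}=K_{\mathrm{sing}}$. On this space both representations
are the restriction of $\Delta^{it}$, and both real structures are the
restriction of $J$. This proves (1).

For $h$ in this space with compactly supported spectral measure,
$s_H(h)=s_K(h)$, because both operators send the separating vector $\Omega$
to $h$. If $H=H_{\mathrm{sing}}$, these elements generate the factor. Then
$\F(K_{\mathrm{sing}})=\F(K)$, so $K=K_{\mathrm{sing}}=H$, and the
isomorphism has the form $\Gamma(O)$. Finally, suppose that
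$\Gamma(O)=\Ad v$ is an inner automorphism of $\Gamma(U)$. Then $v$ lies in
the centralizer of $\phi_U$, which is trivial, so $O=1$.
\end{proof}

\subsection{The factors of Riesz products.}

For a symmetric measure $\mu$, write $\Gamma(\mu)$ for the factor of the
representation with spectral measure $\mu$ and multiplicity one. Fix the
frequencies $n_k$. For sequences $a,b$ in $(-1,1)$ tending to $0$, the Riesz
products $\mu_a$ and $\mu_b$ are equivalent if $\sum(a_k-b_k)^2<\infty$, and
mutually singular otherwise \cite{bm,peyriere}.

\begin{cor}\label{cor:riesz}
If $a$ satisfies \eqref{eq:loglog}, then
\[
\Gamma(\mu_a)\cong\Gamma(\mu_b)\iff\sum_k(a_k-b_k)^2<\infty ,
\]
and $\Out(\Gamma(\mu_a))$ is the group of $\mu_a$-classes of measurable
functions from $(0,\pi)$ to the unit circle.

In particular, let $M_{c,\beta}=\Gamma(\mu_a)$ with $a_k=ck^{-\beta}$, where
$0<c<1$ and $\beta>0$. Then $M_{c,\beta}\cong M_{c',\beta'}$ if and only if
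either $(c,\beta)=(c',\beta')$ or both $\beta$ and $\beta'$ exceed $1/2$.
\end{cor}

\begin{proof}
Under \eqref{eq:loglog}, the measure $\mu_a$ is singular, and it is
self-averaging by Proposition \ref{prop:riesz}. So the first assertion
follows from Theorem \ref{thm:class}(2). The orthogonal operators commuting
with the representation are the multiplications by unimodular functions $F$
with $F(-x)=\overline{F(x)}$, which gives the description of $\Out$.

If $\beta>1/2$, then $\mu_a$ is equivalent to Lebesgue measure on
$[-\pi,\pi]$. If $\beta\leq1/2$, then $\sum_{|a_k|\geq\epsilon}a_k^2$ grows at
least like a multiple of $\log(1/\epsilon)$, so \eqref{eq:loglog} holds. In
that case $\sum(ck^{-\beta}-c'k^{-\beta'})^2$ is finite only for
$(c',\beta')=(c,\beta)$.
\end{proof}

For $1/4<\beta\leq1/2$, the measure $\mu_a*\mu_a$ is absolutely continuous,
because its image modulo $2\pi$ is the Riesz product with square-summable
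coefficients $a_k^2/2$. These values of $\beta$ thus give a continuum of
mutually non-isomorphic factors, all with the usual $\tau$ invariant, whose
free quasi-free states have absolutely continuous spectrum outside the
vacuum and the one-particle space.

\begin{rem}\label{rem:open}
We expect Theorem \ref{thm:unique} to hold whenever $U$ has a nonzero
singular part, but we have not proved this. Even for Riesz products, our
results do not cover all sequences with $\sum a_k^2=\infty$: they say nothing
when $W_\epsilon$ stays bounded, as for $a_k=(k\log k)^{-1/2}$. The loss
comes from condition (c) of Definition \ref{def:sa}. That condition is needed
in Proposition \ref{prop:mean}, where the error in Lemma \ref{lem:twosided}
is summed over all the frequencies of $|f-P_0|^2$.
\end{rem}

\end{document}
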